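\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title[Progressions in sumsets with a fixed number of summands]
{Long arithmetic progressions in sumsets with a fixed number of
summands: exact thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $l\ge3$, and let $A$ be a subset of $\{1,\dots,n\}$ of density
$\alpha$. We determine the order of magnitude of the longest arithmetic
progression that $lA=A+\dots+A$ is forced to contain. There are thresholds
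$1=\alpha_0>\alpha_1>\alpha_2>\dots$, depending on $l$ and tending to zero,
such that the answer is $n^{1/d}$ whenever $\alpha_d<\alpha<\alpha_{d-1}$.
We prove that $\alpha_d$ is exactly $l^{-d}$ for every $l$ beyond a bound
depending on $d$, and that this formula fails when $d$ is large in terms of
$l$. The same thresholds govern sums of distinct elements and sums modulo a
prime.
\end{abstract}

\maketitle

\section{Overview}

For $A\subset[n]=\{1,\dots,n\}$, let $lA$ be the set of sums of $l$
elements of $A$, and let $l^*A$ be the set of sums of $l$ distinct
elements. Write $f(\alpha n,l,n)$ for the largest $L$ such that $lA$
contains an arithmetic progression with $L$ terms whenever
$|A|\ge\alpha n$. Define $f^*$ in the same way from $l^*A$.

Szemer\'edi and Vu \cite{SV} discovered that these functions move in jumps.
For each $d$, the exponent of the guaranteed progression rises to $1/d$ at
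a density within a constant factor of $l^{-d}$. That factor depends on $d$,
so their theorem has content only when $l$ is large in terms of $d$. For a
fixed number of summands, such as three, it has been known since the work
of Freiman, Halberstam and Ruzsa \cite{FHR} that $f$ lies between two
powers of $n$. The two powers are far apart when the density is small.

We prove that the jumps occur for every $l\ge3$ and over the whole range of
positive densities. Between consecutive thresholds, the order of $f$ is
always one of $n,n^{1/2},n^{1/3},\dots$, and each of these occurs. We then
show that the $d$-th threshold equals $l^{-d}$, with no error term, for
every $l\ge l_0(d)$. The second result is a higher-dimensional form of the
Cauchy--Davenport theorem, and also a version of Minkowski's lattice point
theorem in which repeated addition takes the place of convexity.

Two central problems of the subject are not settled here: the case $l=2$,
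and the rate at which the thresholds decay when $l$ is fixed. We return to
them at the end of Section 3.

The paper is arranged as follows.
\begin{itemize}
\item Section 2 collects the known theorems that we use.
\item Section 3 reviews earlier work, gives the constructions that lead to
the definition of the thresholds, and states the results.
\item Section 4 proves the threshold rule, by transferring the problem to
tori in both directions.
\item Section 5 locates the thresholds. Its main tool is an enlargement
lemma for convex sets inside sumsets, which loses nothing at the boundary.
\end{itemize}

\section{Inverse theorems and other tools}

We write $\T=\R/\Z$, $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from
$t$ to $\Z$. Haar probability measure on a compact group is denoted by
$\mu$, and convolutions are taken with respect to it. The letter $p$ always
denotes a prime, and $\Z_p=\Z/p\Z$. The terms of an arithmetic progression
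are required to be distinct.

A symmetric generalized arithmetic progression (GAP) of rank $r$ is a set
$\{\sum_{i=1}^rx_iq_i: x_i\in\Z,\ |x_i|\le N_i\}$, where the $N_i$ are
positive integers. It is proper if all these sums are different. We need
the following strengthening, due to Tao and Vu \cite{TV}, of the structure
theorem of \cite{SV}. We state it only for $\Z_p$.

\begin{theorem}\label{TV}
For every $d\ge1$ there is a positive integer $C_0$ with the following
property. If $A\subset\Z_p$ is non-empty and $k^{d+1}|A|\ge C_0|kA|$, then
either $kA=\Z_p$, or there are $x,x'\in\Z_p$ and a proper symmetric GAP $Q$
of rank $r\le d$ such that
\[
x+Q\subset kA\subset x'+C_0Q,\qquad |Q|\ge k^r|A|/C_0 .
\]
\end{theorem}

A Bohr set of rank $s$ and radius $\delta$ in $\Z_p$ is a set
\[
\{x:\|\gamma_ix/p\|\le\delta\text{ for }1\le i\le s\},
\qquad \gamma_1,\dots,\gamma_s\in\Z_p .
\]
The following two facts are standard; see \cite{TVbook} and, for the
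statement about tori, \cite{Kne}.

\begin{fact}\label{bohr}
A Bohr set of rank $s\ge1$ and radius $\delta$ in $\Z_p$ contains a proper
GAP of rank at most $s$ with at least $c(s,\delta)p$ elements, where
$c(s,\delta)>0$. Its longest edge is an arithmetic progression of length at
least $(c(s,\delta)p)^{1/s}$.
\end{fact}

\begin{fact}[Kneser]\label{kneser}
Non-empty open sets $U,V\subset\T^m$ satisfy
$\mu(U+V)\ge\min\{1,\mu(U)+\mu(V)\}$. If $S$ contains $0$ and generates a
finite abelian group $G$, then $hS=G$ for all $h\ge2|G|/|S|$.
\end{fact}

We also use three classical facts from geometry \cite{Gru}. The first is
Brunn's theorem: for a convex body in $\R^d$, the $(d-1)$-th root of the
area of a parallel section is concave on its support. The second is that a
convex body in $\R^d$ with centroid $\xi$ contains $\xi+(\xi-\eta)/d$
whenever it contains $\eta$. The third is Mahler's theorem: a sequence of
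lattices with bounded determinants and with shortest vectors bounded away
from zero has a convergent subsequence.

\section{Long arithmetic progressions in $lA$}

\subsection{Some previous results}
Two summands behave differently from three or more. Improving on Bourgain
\cite{Bou}, Green \cite{Gre} found progressions of length
$\exp(c\sqrt{\log n})$ in $2A$ for dense $A$. Ruzsa \cite{Ruz} constructed
dense sets for which $2A$ has no progression of length
$\exp((\log n)^{2/3+\ep})$.

For three summands, Freiman, Halberstam and Ruzsa \cite{FHR} obtained a
power of $n$, and showed that the exponent can be as small as
$O(1/\log(1/\alpha))$. The lower bound has been improved many times; see
\cite{Gre,San,Hen,SS}. Recently Fei \cite{Fei} and Hosseini, Kelley and
Lovett \cite{HKL} proved that $2A-2A$ contains a Bohr set of rank
$O(\log^3(2/\alpha))$. These results estimate the exponent as
$\alpha\to0$. They do not determine it at a given density.

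For many summands, S\'ark\"ozy \cite{Sar} and Lev \cite{Lev} treated the
range $l|A|\ge Cn$. Szemer\'edi and Vu \cite{SV} proved that $lA$ contains
a progression of length $c_dl|A|^{1/d}$ once $l^d|A|\ge C_dn$, showed that
this is sharp apart from the constants, and asked for the exact positions
of the thresholds.

\subsection{Two constructions}
An arithmetic progression in a torus follows a coset of a subtorus, and it
takes more conditions on the difference to stay close to a coset of higher
codimension. This suggests the following definition. By a \emph{flat} we
mean a coset of a closed connected subgroup of $\T^m$.

\begin{defn}\label{def}
For $d\ge1$, an open set $U\subset\T^m$ is \emph{$d$-admissible} if $lU$
contains no flat of codimension less than $d$. The \emph{threshold}
$\alpha_d=\alpha_d(l)$ is the supremum of $\mu(U)$ over all $d$-admissible
sets in all dimensions $m$. We put $\alpha_0=1$.
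\end{defn}

A flat of codimension $s$ in $\T^m$ projects onto some $m-s$ of the
coordinates. It therefore has a point with at most $s$ non-zero
coordinates. So $U$ is $d$-admissible if every point of $lU$ has at least
$d$ non-zero coordinates.

\medskip\noindent\emph{The box.}
The set $(0,1/l)^d\subset\T^d$ has this property. It is the continuous form
of the constructions in \cite{FHR,SV}, and it gives
\begin{equation}\label{box}
\alpha_d(l)\ge l^{-d}.
\end{equation}

\noindent\emph{The box with one exception.}
This construction imitates Frankl's multiply intersecting families
\cite{Fra}. Let $U$ consist of the points of $\T^{d+l}$ with at most one
coordinate outside $(0,1/l)$. In a sum of $l$ such points at most $l$
coordinates are affected by an exception, and the others are non-zero.
Hence
\begin{equation}\label{frankl}
\alpha_d(l)\ge\mu(U)=\frac{1+(d+l)(l-1)}{l^l}\;l^{-d}.
\end{equation}

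\subsection{The threshold rule}
Our first result says that the thresholds describe $f$ and $f^*$ up to
constant factors at all other densities.

\begin{theorem}\label{rule}
Let $l\ge3$. The sequence $\alpha_d(l)$ is strictly decreasing and tends to
zero, and $\alpha_1(l)=1/l$. If $d\ge1$ and
$\alpha_d(l)<\alpha<\alpha_{d-1}(l)$, then there are positive constants $c$
and $C$, depending on $l$ and $\alpha$, such that for all large $n$
\[
cn^{1/d}\le f^*(\alpha n,l,n)\le f(\alpha n,l,n)\le Cn^{1/d}.
\]
\end{theorem}

Our second result says that the box is exactly optimal when there are
enough summands.

\begin{theorem}\label{exact}
For every $d\ge1$ there is an $l_0(d)$ such that $\alpha_d(l)=l^{-d}$ for
all $l\ge l_0(d)$.
\end{theorem}

A condition of this kind is necessary. By \eqref{frankl}, we have
$\alpha_d(l)>l^{-d}$ as soon as $1+(d+l)(l-1)>l^l$. For example,
$\alpha_d(3)>3^{-d}$ for all $d\ge11$.

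\begin{corollary}\label{cor}
Fix $d\ge1$, $l\ge l_0(d)$ and $\ep>0$. There are $c,C>0$ such that the
following holds for large $n$. If $A\subset[n]$ and
$l^d|A|\ge(1+\ep)n$, then $l^*A$ contains an arithmetic progression of
length $cn^{1/d}$. There is a set $A\subset[n]$ with $l^d|A|\ge(1-\ep)n$
for which $lA$ contains no arithmetic progression longer than
$Cn^{1/(d+1)}$.
\end{corollary}

Theorem \ref{exact} also has a geometric meaning. If $U\subset\T^d$ is
open, $\mu(U)>l^{-d}$ and $l\ge l_0(d)$, then $lU$ contains a closed
geodesic. For convex $U$ this is Minkowski's theorem.

\subsection{Finite fields and generalized progressions}
The bounds in Theorem \ref{rule} and Corollary \ref{cor} come from the next
two theorems, which also cover sums modulo a prime.

\begin{theorem}\label{lower}
Let $l\ge3$, $d\ge1$ and $\alpha>\alpha_d(l)$. There is a $\delta>0$ such
that the following holds for all large $p$ and $n$.
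\begin{enumerate}
\item[(a)] If $A\subset\Z_p$ and $|A|\ge\alpha p$, then $l^*A$ contains a
translate of a Bohr set of rank at most $d-1$ and radius $\delta$.
\item[(b)] If $A\subset[n]$ and $|A|\ge\alpha n$, then $l^*A$ contains a
translate of a proper GAP of rank at most $d$ with at least $\delta n$
elements.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{upper}
Let $l\ge3$, $d\ge1$ and $\alpha<\alpha_d(l)$. There is a $C$ such that the
following holds for all large $p$ and $n$.
\begin{enumerate}
\item[(a)] For some $A\subset\Z_p$ with $|A|\ge\alpha p$, the set $lA$
contains no arithmetic progression longer than $Cp^{1/d}$.
\item[(b)] For some $A\subset[n]$ with $|A|\ge\alpha n$, the set $lA$
contains no arithmetic progression longer than $Cn^{1/(d+1)}$.
\end{enumerate}
\end{theorem}

Thus, for $\alpha_{d+1}<\alpha<\alpha_d$ and $d\ge1$, the guaranteed
progression modulo $p$ has order $p^{1/d}$, and $d$ is the least possible
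rank in Bogolyubov's lemma for $lA$.

\medskip\noindent\textbf{Question.}
\emph{For fixed $l\ge3$, does $\alpha_d(l)$ decay exponentially in $d$?}
\medskip

This is the part of the polynomial Bogolyubov conjecture for $\Z_p$ that
concerns the rank, and we do not improve the known bounds for it. Our
$l_0(d)$ is also very large, while \eqref{frankl} only forces it to be at
least of order $\log d/\log\log d$. For $l=2$, Ruzsa's construction shows
that Theorem \ref{rule} is false, and our method gives no information on
the gap between his bound and Green's.

\section{Proofs of Theorems \ref{rule}, \ref{lower} and \ref{upper}}

We first show that the thresholds are distinct. For the upper bounds we
pull an admissible set back along a random homomorphism, as in
\cite{FHR,Ruz}. For the lower bounds we go the other way: a sequence of
dense sets has a limit on a compact connected group, and the density points
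of the limit form an open subset of a torus. Limits of this kind were
studied by Szegedy \cite{Sze}; they are a qualitative form of Green's
arithmetic regularity lemma \cite{GreReg}. Throughout the section $l\ge3$
is fixed.

\subsection{The thresholds are distinct}
If $\xi\in\Z^m$ is primitive, then each fibre $\{x:\xi\cdot x=t\}$ is a
translate of a torus of dimension $m-1$. Definition \ref{def} gives the
following.

\begin{fact}\label{slice}
If an open set $U\subset\T^m$ has relative measure greater than $\alpha_d$
in such a fibre, then $lU$ contains a flat of codimension at most $d$.
\end{fact}

\begin{lemma}\label{distinct}
We have $\alpha_1=1/l$, and $\alpha_d\ge\alpha_{d+1}+\alpha_{d+1}^2/2$ for
all $d\ge1$.
\end{lemma}

\begin{proof}
If $\mu(U)>1/l$, then $\mu((l-1)U)+\mu(U)>1$ by Fact \ref{kneser}, so $lU$
is the whole torus. With \eqref{box} this gives $\alpha_1=1/l$.

Let $U$ be $(d+1)$-admissible, of measure $\beta>0$. At a point $z$ outside
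$lU$ we have $\sum_\xi\widehat{1_U}(\xi)^le(\xi\cdot z)=0$. By Parseval's
identity, some $\xi\ne0$ satisfies
$|\widehat{1_U}(\xi)|\ge\beta^{(l-1)/(l-2)}\ge\beta^2$. Let $g(t)$ be the
relative measure of $U$ in the fibre over $t$ of the primitive vector in
the direction of $\xi$. Then $g$ has mean $\beta$ and
$\int|g-\beta|\ge\beta^2$, so $\sup g\ge\beta+\beta^2/2$. Fact \ref{slice}
gives $\sup g\le\alpha_d$.
\end{proof}

The thresholds are positive by \eqref{box}. Hence they decrease strictly,
and their limit is zero.

\subsection{Proof of Theorem \ref{upper}}

\begin{lemma}\label{relations}
Let $D\subset\T^m$ be a compact set containing no flat of codimension less
than $d$. There is an integer $M$ with the following property. If $L\ge M$
and $x,x+y,\dots,x+Ly\in D$, then there are $d$ linearly independent
vectors $\xi\in\Z^m\cap[-M,M]^m$ with $\|\xi\cdot y\|\le M/L$.
\end{lemma}

\begin{proof}
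Suppose that $(x_j,y_j,L_j)$ is a counterexample for $M=j$. Pass to a
subsequence along which $x_j\to x$ and $L_j\|\xi\cdot y_j\|$ converges in
$[0,\infty]$ for every $\xi\in\Z^m$. The vectors for which the limit is
finite form a subgroup $\Xi$, and its rank is less than $d$ by the choice
of the counterexamples.

Choose positive integers $K_j$ with $K_j/L_j\to0$ so slowly that
$K_j\|\xi\cdot y_j\|\to\infty$ for every $\xi\notin\Xi$. The average of
$e(\xi\cdot(x_j+iy_j))$ over $0\le i<K_j$ tends to $e(\xi\cdot x)$ if
$\xi\in\Xi$, and to $0$ otherwise. So the uniform measures on these
progressions converge to the Haar measure on $x+\Xi^\perp$. This coset lies
in $D$ and contains a flat of codimension less than $d$, a contradiction.
\end{proof}

Let $\alpha<\alpha_d$. Inside a suitable $d$-admissible set choose a finite
union $V\subset\T^m$ of closed boxes with $\mu(V)>\alpha$. Let $M$ be given
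by Lemma \ref{relations} for $D=lV$.

For (b), take independent uniform $\theta_0,\theta\in\T^m$ and put
\[
A=\{a\in[n]:\theta_0+a\theta\in V\}.
\]
The points $\theta_0+a\theta$ are uniform and pairwise independent, so
$|A|\ge\alpha n$ with probability $1-o(1)$. Suppose that $lA$ contains a
progression with $L+1>M$ terms and difference $q>0$. Then $q\le ln/L$, and
$y=q\theta$ satisfies the conclusion of the lemma. For a fixed $q$ this has
probability at most $(2M+1)^{md}(2M/L)^d$. The total probability is
$O(n/L^{d+1})$, which is below $1/2$ when $L$ is a large constant multiple
of $n^{1/(d+1)}$.

For (a), take $\theta_0,\theta$ uniformly from $(p^{-1}\Z/\Z)^m$ and define
$A\subset\Z_p$ by the same condition. Again $|A|\ge\alpha p$ with
probability $1-o(1)$. Independent vectors in $[-M,M]^m$ stay independent
modulo a large prime. So for $L\le p$ each of the $p-1$ differences has
probability $O((2M/L+1/p)^d)=O(L^{-d})$, and we take for $L$ a large
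constant multiple of $p^{1/d}$. If this exceeds $p$, there is nothing to
prove. \qed

\subsection{The limit group}
Let $A_j\subset\Z_{p_j}$, where $p_j\to\infty$. Fix a non-principal
ultrafilter. In this subsection and in \S\ref{endlower}, limits are taken
along it, and ``most $j$'' means a set of indices belonging to it. For an
element $\gamma=(\gamma_j)$ of the ultraproduct of the groups $\Z_{p_j}$,
put
\[
c(\gamma)=\lim\E_{x\in\Z_{p_j}}1_{A_j}(x)e(-\gamma_jx/p_j).
\]
Parseval's identity gives $\sum|c(\gamma)|^2\le1$. Let $\Gamma$ be the
group generated by $\chi=(1,1,\dots)$ and the elements with
$c(\gamma)\ne0$. It is countable and torsion-free. Let $G$ be its compact
dual, so that each $\gamma\in\Gamma$ is a homomorphism $G\to\T$. Let
$a\in L^2(G)$ have Fourier coefficients $c(\gamma)$.

A finite list $\gamma^1,\dots,\gamma^r\in\Gamma$ defines maps to $\T^r$,
\[
\phi(g)=(\gamma^i(g))_{i\le r},\qquad
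\phi_j(x)=(\gamma^i_jx/p_j)_{i\le r}.
\]
For every continuous function $F$ on $\T^r$,
\begin{equation}\label{limit}
\lim\E\,F\circ\phi_j=\int_G F\circ\phi,\qquad
\lim\E\,1_{A_j}\cdot F\circ\phi_j=\int_G a\cdot F\circ\phi .
\end{equation}
This holds for characters by definition, and in general by uniform
approximation. It follows that $0\le a\le1$. Also
$\phi_j(\Z_{p_j})\subset\phi(G)$ for most $j$. Indeed, $\phi(G)$ is the
annihilator of the finitely generated group of integer relations among the
$\gamma^i$, and each relation holds for most $j$.

The next lemma is where we need three summands.

\begin{lemma}\label{transfer}
Suppose that $a^{*l}$ is positive on a non-empty set of the form
$W=\{g:\gamma^i(g)=t_i\text{ for }1\le i\le s\}$. Then there is a
$\delta>0$ such that, for most $j$, the set $l^*A_j$ contains a translate
of a Bohr set of rank $s$ and radius $\delta$.
\end{lemma}

\begin{proof}
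By continuity, $a^{*l}\ge6\ep$ on $W$ for some $\ep>0$. The set
$\Delta=\{\gamma:|c(\gamma)|\ge\ep\}$ is finite. For most $j$, every
Fourier coefficient of $1_{A_j}$ outside $\{\gamma_j:\gamma\in\Delta\}$ has
modulus at most $2\ep$, since exceptions would define a further element of
$\Delta$.

Define $\phi$ and $\phi_j$ from the list consisting of
$\gamma^1,\dots,\gamma^s$ followed by the elements of $\Delta$, and let
$F(y)=\operatorname{Re}\sum_{\gamma\in\Delta}c(\gamma)^le(y_\gamma)$. As
$l\ge3$, Parseval's identity gives the uniform bounds
\[
|a^{*l}-F\circ\phi|\le\ep,\qquad
|1_{A_j}^{*l}-F\circ\phi_j|\le3\ep\quad\text{for most }j.
\]
By compactness there is a $\delta>0$ such that $F(y)\ge4\ep$ whenever
$y\in\phi(G)$ and $\|y_i-t_i\|\le2\delta$ for $i\le s$. So, for most $j$,
we have $1_{A_j}^{*l}(x)\ge\ep$ whenever
$\|\gamma_j^ix/p_j-t_i\|\le2\delta$ for $i\le s$. Such an $x$ has at least
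$\ep p_j^{l-1}$ representations, of which only $O(p_j^{l-2})$ repeat a
summand. Hence $x\in l^*A_j$.

By \eqref{limit}, for most $j$ some $x$ satisfies these $s$ inequalities
with $\delta$ in place of $2\delta$. We take it as the centre of the Bohr
set.
\end{proof}

\subsection{Density points}

\begin{lemma}\label{density}
Let $E\subset G$ be measurable and $\ep>0$. There are a continuous
surjective homomorphism $\pi:G\to\T^m$, through which $\chi$ factors, and
an open set $U\subset\T^m$, such that $\mu(E\setminus\pi^{-1}U)<\ep$ and
$1_E^{*l}>0$ on $\pi^{-1}(lU)$.
\end{lemma}

\begin{proof}
A basis of a finitely generated subgroup of $\Gamma$ containing $\chi$
defines a surjection $\pi:G\to\T^m$. Let $E'$ be the set of $y\in\T^m$ such
that $E$ has relative measure greater than $1-1/l$ in $\pi^{-1}(y)$. By
martingale convergence, we can choose the subgroup so that
$\mu(E\setminus\pi^{-1}E')<\ep/2$. Let $I=[-r,r]^m$ and
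\[
U=\{x:\mu((x+I)\setminus E')<l^{-m-1}\mu(I)\}.
\]
This set is open, and Lebesgue's density theorem gives
$\mu(E'\setminus U)<\ep/2$ for small $r$.

Suppose that $\pi(z)=x_1+\dots+x_l$ with $x_i\in U$. Choose
$(g_1,\dots,g_l)\in G^l$ uniformly subject to $\sum g_i=z$. Condition on
the event, of positive probability, that $\pi(g_i)\in x_i+[-r/l,r/l]^m$ for
all $i<l$. Then each $\pi(g_i)$, including the last, lies in $x_i+I$ and
has density at most $l^m/\mu(I)$. So it misses $E'$ with probability less
than $1/l$, and with positive probability all the projections lie in $E'$.
Given such projections, each $g_i$ is uniform in its fibre and misses $E$
with probability less than $1/l$. Hence $1_E^{*l}(z)>0$.
\end{proof}

\subsection{Proofs of Theorems \ref{lower} and \ref{rule}}\label{endlower}
If Theorem \ref{lower}(a) fails, take counterexamples $A_j\subset\Z_{p_j}$
with radius $1/j$ and $p_j\to\infty$. The set $E=\{a>0\}$ has measure at
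least $\int a\ge\alpha$, and $a^{*l}$ is positive wherever $1_E^{*l}$ is.
Lemma \ref{density} provides a set $U$ with $\mu(U)>\alpha_d$, so $lU$
contains a flat of codimension at most $d-1$. Lemma \ref{transfer}, applied
to the preimage of this flat, gives a contradiction.

For (b), regard $A\subset[n]$ as a subset of $\Z_p$, where $2ln<p\le4ln$.
We claim that $l^*A$ contains, modulo $p$, a translate of a Bohr set of
rank at most $d$ and radius bounded below. Otherwise take counterexamples
as before, and let $\beta=\lim n_j/p_j>0$. By \eqref{limit}, the set $E$
has measure at least $\alpha\beta$ and lies in $\chi^{-1}[0,\beta]$ up to a
null set. Apply Lemma \ref{density} with $\ep<(\alpha-\alpha_d)\beta$, and
write $\chi=\xi\cdot\pi$ with $\xi\in\Z^m\setminus\{0\}$. The set
$\{x:\xi\cdot x\in[0,\beta]\}$ has measure $\beta$, and $U$ has relative
measure greater than $\alpha_d$ in it. It is a union of fibres of a
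primitive vector. So $lU$ contains a flat of codimension at most $d$ by
Fact \ref{slice}, and Lemma \ref{transfer} proves the claim.

Fact \ref{bohr} now gives a large proper GAP modulo $p$. For integers in
$[ln]$, the congruence $x+y\equiv z+w\pmod p$ is an equality. Hence the GAP
lifts to $\Z$, and (b) follows.

Theorem \ref{rule} follows from Lemma \ref{distinct}, Theorem
\ref{lower}(b), and Theorem \ref{upper}(b) with $d-1$ in place of $d$. For
$d=1$ the upper bound is trivial. \qed

\section{Proof of Theorem \ref{exact}}

We begin with an outline. A counterexample can be lifted to a dense set of
lattice points in a cube of $\R^d$, in such a way that reduction modulo $p$
becomes reduction modulo a lattice $l\Lambda$. The hypothesis
$\alpha>l^{-d}$ says that the mass of the lifted set exceeds $\det\Lambda$.
If the set were convex, it would contain a segment joining two points that
are congruent modulo $\Lambda$, and this would yield a long progression.

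Iterated sums are nearly convex, by the Shapley--Folkman theorem (see
\cite{FMMZ}). But discarding a boundary layer costs a factor $1-O(1/l)$ in
volume, and we can afford no loss at all. We instead start with a convex
set that the sumsets fill completely, and enlarge it by using one extreme
point at a time. Each step recovers a fixed proportion of the missing
volume, however small that volume is. A bounded number of steps suffices.

By Lemma \ref{distinct} we may assume $d\ge2$. In this section $c$ and $C$
denote positive constants that depend \emph{only on $d$}, and $l$ is
sufficiently large in terms of $d$. In view of \eqref{box}, suppose for a
contradiction that $l^{-d}<\alpha<\alpha_d(l)$ for some $\alpha$. Theorem
\ref{upper}(a) gives, for all large $p$, a set $A_p\subset\Z_p$ with
$|A_p|\ge\alpha p$ such that
\begin{equation}\label{short}
\text{every arithmetic progression in $lA_p$ has length }
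O_{l,\alpha,d}(p^{1/d}).
\end{equation}
We translate so that $0\in A_p$. We keep $l$ and $\alpha$ fixed, let
$p\to\infty$, and pass to subsequences freely. Put $B=[-1,1]^d$.

\subsection{Closed segments give long progressions}

\begin{lemma}\label{chord}
Let $\Gamma\subset\R^d$ be a lattice, and let $\psi:\Gamma\to\Z_p$ be a
homomorphism that takes at least $\beta p$ values on $\Gamma\cap B$. Let
$y\in\Gamma$ and $u\in\ker\psi\setminus\{0\}$. Then the image of the set of
lattice points within distance $\rho$ of the segment $[y,y+u]$ contains an
arithmetic progression of length $\Omega_{d,\beta,\rho}(p^{1/(d-1)})$.
\end{lemma}

\begin{proof}
Project $B$ onto $u^\perp$. The pigeonhole principle gives two points of
$\Gamma\cap B$ with different values whose difference $w$ is within
$\eta=O((\beta p)^{-1/(d-1)})$ of the line $\R u$. For $0\le j\le\rho/\eta$
there is an integer $n_j$ such that $y+jw-n_ju$ is within $\rho$ of the
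segment. Its image is $\psi(y)+j\psi(w)$, and $\psi(w)\ne0$.
\end{proof}

\subsection{Lifting to Euclidean space}
Let $C_0$ be as in Theorem \ref{TV}, and put
$k=\lfloor l/(6C_0+1)\rfloor\ge cl$. For large $l$ we have
$k^{d+1}|A_p|\ge k^{d+1}l^{-d}p\ge C_0p$. Also $kA_p\ne\Z_p$ by
\eqref{short}. So Theorem \ref{TV} provides a GAP $Q$ with
$|Q|\ge\alpha p/C_0$. By \eqref{short} its rank is exactly $d$, and all its
parameters $N_i$ tend to infinity with $p$.

Write $Q=\psi(\Gamma^0\cap B)$, where $\Gamma^0=\prod_iN_i^{-1}\Z$ and
$\psi:\Gamma^0\to\Z_p$ is a homomorphism. The set $lA_p$ contains a
translate of $(6C_0+1)Q=\psi(\Gamma^0\cap(6C_0+1)B)$. Lemma \ref{chord}
with $y=0$ and $\rho=1$, together with \eqref{short}, shows that for large
$p$
\begin{equation}\label{kernel}
\ker\psi\cap6C_0B=\{0\}.
\end{equation}

Since $0\in kA_p\subset x'+C_0Q$, we have $kA_p\subset2C_0Q$. Thus each
$z\in kA_p$ has a unique lift $\tilde z\in\Gamma^0\cap2C_0B$. For
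$z\in A_p$, induction and \eqref{kernel} show that the lift of $jz$ is
$j\tilde z$ for all $j\le k$. Therefore $\tilde z\in(2C_0/k)B$.

Now dilate everything by $k/(2C_0)$, keeping the names $\Gamma^0$ and
$\psi$. The set $A_p$ is lifted to a set $X_p\subset\Gamma^0\cap B$
containing $0$. The kernel has no non-zero point in $3kB$, and the covering
radius of $\Gamma^0$ tends to zero. From $\prod N_i\le|Q|\le p$ we get
\[
\det\Gamma^0\ge cl^d/p,\qquad |X_p|\det\Gamma^0\ge c .
\]
The cells of $\Gamma^0$ at the points of $X_p$ lie within distance $o(1)$
of $X_p$, so $\Vol(\conv X_p)\ge c$.

In particular $X_p$ generates a lattice $\Gamma_p$ of full rank. Its cosets
in $\Gamma^0$ have representatives in $dB$, and the corresponding
translates of $X_p$ are disjoint subsets of $(d+1)B$. Hence its index is at
most $C$, and its covering radius also tends to zero. As
$\psi(\Gamma_p)=\Z_p$, we may write
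\[
\Gamma_p\cap\ker\psi=l\Lambda_p,\qquad
\det\Lambda_p=l^{-d}p\det\Gamma_p\ge c .
\]
Here $l\Lambda_p$ denotes a dilate, and the non-zero vectors of $\Lambda_p$
have length at least $c$.

Give each point of $X_p$ the mass $\det\Gamma_p$. The total mass is at
least $\alpha l^d\det\Lambda_p$ and at most $2^d+o(1)$. Along a
subsequence, $\Lambda_p$ converges to a lattice $\Lambda$, the sets $X_p$
converge in the Hausdorff metric to a compact set $X\subset B$, and the
masses converge weakly to a density $a$ with $0\le a\le1_X$. Put
$H=\conv X$ and $v=\det\Lambda$. Since $\alpha l^d>1$,
\begin{equation}\label{mass}
c\le v<\int a\le\Vol(H)\le2^d,\qquad |\Lambda\cap2B|\le C .
\end{equation}

\subsection{Full convex sets}
Let $\Sigma_m$ be the set of points of $\R^d$ that have a neighbourhood $V$
with $V\cap\Gamma_p\subset mX_p$ for all large $p$. It is an open subset of
$mX$. Each point of $X$ is a limit of points of $X_p$, so
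\begin{equation}\label{add}
\Sigma_m+X\subset\Sigma_{m+1},\qquad
\Sigma_m+\Sigma_{m'}\subset\Sigma_{m+m'} .
\end{equation}

\begin{defn}
A non-empty open convex set $K$ is \emph{$m_0$-full} if
$mK\subset\Sigma_m$ for all $m\ge m_0$. A set \emph{packs} if no two of its
points differ by a non-zero element of $\Lambda$.
\end{defn}

A full set lies in $H$, and a measurable set that packs has volume at most
$v$. Our goal is a $C$-full set that does not pack. We have two ways of
producing full sets. The first is a version of the filling lemma of
\cite{SV}.

\begin{lemma}\label{filling}
There is a $C$-full set of volume at least $c$.
\end{lemma}

\begin{proof}
Choose $w_1,\dots,w_d\in X_p$ with determinant of largest absolute value.
By Cramer's rule, every point of $X_p$ has coordinates in $[-1,1]$ in this
basis. So that absolute value lies between $c$ and $C$. Let $\Gamma'$ be
the lattice generated by the $w_i$. Then $|\Gamma_p/\Gamma'|\le C|X_p|$.
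The image of $X_p$ in this quotient contains $0$, generates it, and has at
least $3^{-d}|X_p|$ elements. By Fact \ref{kneser},
$hX_p+\Gamma'=\Gamma_p$ for some $h\le C$ independent of $p$.

A point of $\Gamma_p$ with coordinates in $[h,2h]$ is therefore of the form
$x+\sum n_iw_i$, with $x\in hX_p$ and integers $0\le n_i\le3h$. It lies in
$m_1X_p$, where $m_1=(3d+1)h$. Pass to a subsequence along which the $w_i$
converge. We obtain an open parallelepiped $P\subset B$ of volume at least
$c$ with $m_1P\subset\Sigma_{m_1}$.

Shrink $P$ by a factor $2$ about its centre, and call the result $K$. The
distance from $K$ to the complement of $P$ is at least $c$. Let
$m=qm_1+r$ with $0\le r<m_1$. If $q\ge C$, then $mK\subset qm_1P$, and this
set lies in $\Sigma_m$ by \eqref{add}, because $0\in X$.
\end{proof}

The second way is needed when $X$ is almost convex. It uses the regions of
Macbeath \cite{Mac} and their standard comparison with caps, which we prove
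on the way. Put
\[
\kappa=\tfrac13(2d+1)^{-d},\qquad \ep=\kappa/2 .
\]

\begin{lemma}\label{start}
There is a $C$-full set $K_0$ of volume at least $c$ such that
\[
\Vol(H)-v\ge\ep\Vol(H\setminus K_0).
\]
\end{lemma}

\begin{proof}
If $\Vol(H)-v\ge\ep\Vol(H)$, use Lemma \ref{filling}. Otherwise choose a
compact convex set $K\subset H$ that maximizes
\[
\Phi(K)=\int_Ka-(1-\kappa)\Vol(K).
\]
Such a set exists by Blaschke's selection theorem. By \eqref{mass},
\begin{equation}\label{phi}
\kappa\Vol(K)\ge\Phi(K)\ge\Phi(H)>v-(1-\kappa)\Vol(H).
\end{equation}
The right side exceeds $\kappa\Vol(H)/2$, so $\Vol(K)\ge\Vol(H)/2\ge c$.
Rearranging \eqref{phi} gives $\Vol(H)-v\ge\kappa\Vol(H\setminus K)$. It
remains to show that the interior $K_0$ of $K$ is $2$-full.

Let $T$ be the intersection of $K$ with a half-space. Removing $T$ cannot
increase $\Phi$, so
\begin{equation}\label{cap}
\int_T(1-a)\le\kappa\Vol(T).
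\end{equation}
Fix $y\in K_0$, and let $M=K\cap(2y-K)$. We claim that $M$ lies in such a
cap $T$ of volume at most $(2d+1)^d\Vol(M)$. To see this, take $y$ as the
origin, let $\xi$ be the centroid of the polar body $K^\circ$, and put
$T=\{x\in K:\xi\cdot x\ge-1\}$. As $\xi\in K^\circ$, we have $M\subset T$.
For $\eta\in K^\circ$ and $x\in T$, the relation
$\xi+(\xi-\eta)/d\in K^\circ$ gives
\[
\eta\cdot x\ge(d+1)\,\xi\cdot x-d\ge-(2d+1).
\]
Hence $T\subset(2d+1)M$, which proves the claim.

By \eqref{cap}, $\int_Ma\ge\frac23\Vol(M)$. Choose a convex body $M'$ in
the interior of $M$ with $\int_{M'}a>\frac12\Vol(M)$. Then $z-M'\subset M$
for all $z$ in a neighbourhood of $2y$. For large $p$ we have
$|X_p\cap M'|>\frac12|\Gamma_p\cap M|$. If $z$ is a point of $\Gamma_p$ in
that neighbourhood, the sets $X_p\cap M'$ and $z-(X_p\cap M')$ must
therefore meet. Thus $2y\in\Sigma_2$.

Next choose $b\in X\cap M$. The midpoint $y'$ of $y$ and $2y-b$ lies in
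$K_0$, so $3y=2y'+b\in\Sigma_3$. Every $m\ge2$ is a sum of twos and threes,
and \eqref{add} completes the proof.
\end{proof}

\subsection{The enlargement lemma}
Let $c_0=c_0(d)\le1$ be a positive lower bound for $\Vol(K_0)$. The
following is the main lemma of the proof.

\begin{lemma}\label{enlarge}
Let $K$ be an $m_0$-full set of volume at least $c_0$ that packs. Put
$D=\Vol(H\setminus K)$, and suppose that $\Vol(H)-v\ge\ep D$. Then there is
a $Cm_0$-full set $K'$ with $\Vol(K')\ge\Vol(K)+cD$.
\end{lemma}

\begin{proof}
\emph{A large cap.}
Let $N\le C$ be the number of non-zero vectors $u\in\Lambda\cap2B$. For
each of them, a hyperplane separates $K$ from $K+u$. So there is a non-zero
linear form $f_u$ with $\sup_Kf_u-\inf_Kf_u\le f_u(u)$. The set
\[
P=\{x\in H:\inf\nolimits_Kf_u<f_u(x)<\sup\nolimits_Kf_u
\text{ for all these }u\}
\]
packs, since $H\subset B$. Hence
$\Vol(H\setminus P)\ge\Vol(H)-v\ge\ep D>0$. The set $H\setminus P$ is
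covered by $2N$ closed half-spaces disjoint from $K$. One of them, say
$\{f\ge t\}$, meets $H$ in volume at least $\ep D/(2N)$.

The maximum of $f$ on $H$ is attained at a point $b\in X$. Put $g=f(b)-f$
and $h=f(b)-t>0$. Then $g\ge0$ on $H$ and $g>h$ on $K$. For $s>0$, let
\[
K^s=b+s(K-b).
\]

\medskip\noindent\emph{A copy of $K$ that enters the cap.}
Let $F(r)=\Vol(H\cap\{g\le r\})$ and $w=\max_Hg$. By Brunn's theorem, if
$0\le r\le r'\le w/2$, then the section of $H$ at $g=r'$ has at least
$2^{1-d}$ times the area of the section at $g=r$. Put
$\sigma=\ep/(2^{d+1}N)$. If $h/\sigma\le w/2$, integration gives
\[
F(h/\sigma)\ge2^{1-d}F(h)/\sigma\ge2D,
\]
so $K$ has volume at least $D$ in $\{g\le h/\sigma\}$. If $h/\sigma>w/2$,
then all of $K$ lies in $\{g\le2h/\sigma\}$. As $D\le2^d$, in both cases
$K$ has volume at least $c_02^{-d}D$ in $\{g\le2h/\sigma\}$.

The homothety with centre $b$ and ratio $\rho=\sigma/2$ maps this region
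into $\{g\le h\}$, which misses $K$. Since $\rho\ge c$, there is a constant
$c_1=c_1(d)>0$ with
\begin{equation}\label{gain}
\Vol(K\cup K^\rho)\ge\Vol(K)+c_1D .
\end{equation}

\medskip\noindent\emph{Removing the short chords.}
Define $\lambda\in(0,1)$ by $\lambda^{-d}-1=c_1/4$. Suppose that a ray from
$b$ meets $K$ in the interval of distances $(r_1,r_2)$. Then $r_1>0$, and
the interval $(0,r_1)$ of the ray lies in $H\setminus K$. Call the ray
\emph{good} if $r_1<\lambda r_2$, and \emph{bad} otherwise. The good rays
are exactly those that meet the open convex set $K\cap K^\lambda$. Their
union, with $b$ removed, is therefore an open convex cone. Let $K'$ be the
intersection of this cone with $\conv(K\cup K^\rho)$. It is open and
convex, and meets each good ray in $(\rho r_1,r_2)$.

On a bad ray, the intersections with $K$ and with $K^\rho$ each have
$r^{d-1}\,dr$-measure at most $\lambda^{-d}-1$ times that of $(0,r_1)$.
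Integrating over the directions, we find that the part of $K\cup K^\rho$ on
bad rays has volume at most $2(\lambda^{-d}-1)D=c_1D/2$. By \eqref{gain},
\[
\Vol(K')\ge\Vol(K)+c_1D/2 .
\]

\medskip\noindent\emph{The set $K'$ is full.}
Let $x\in K'$ be at distance $r$ from $b$. If $r>r_1$, then $x\in K$ and
$mx\in\Sigma_m$ for all $m\ge m_0$. Otherwise $s_0=r/r_1$ lies in
$(\rho,1]$. As the ray is good, $x\in K^s$ for every
$s\in(\lambda s_0,s_0)$. If
\[
m>\max\Big\{\frac1{(1-\lambda)\rho},\ \frac{m_0}{\lambda\rho}\Big\},
\]
this interval contains a fraction $j/m$ with $m_0\le j\le m$. Then
$mx=jy+(m-j)b$ for some $y\in K$. Since $jy\in\Sigma_j$ and $b\in X$, it
follows from \eqref{add} that $mx\in\Sigma_m$.
\end{proof}

\subsection{End of the proof}
Start with the set $K_0$ of Lemma \ref{start}. As long as $K_i$ packs,
apply Lemma \ref{enlarge} to obtain $K_{i+1}$. The numbers
$D_i=\Vol(H\setminus K_i)$ decrease, so the hypotheses
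$\Vol(K_i)\ge c_0$ and $\Vol(H)-v\ge\ep D_i$ persist. While $K_i$ packs we
also have
\[
D_i\ge\Vol(H)-v\ge\ep D_0>0 .
\]
Thus each step lowers $D_i$ by at least $c\ep D_0$, and the process stops
within $1/(c\ep)$ steps. This number depends only on $d$. We arrive at a
$C$-full set $K$ containing two points $y$ and $y+u$ with
$u\in\Lambda\setminus\{0\}$.

For $l\ge C$, the compact segment $[ly,ly+lu]$ lies in $\Sigma_l$. So there
is a $\rho>0$ such that, for large $p$, all points of $\Gamma_p$ within
$2\rho$ of it belong to $lX_p$. Choose $y_p\in\Gamma_p$ tending to $ly$ and
$u_p\in l\Lambda_p\subset\ker\psi$ tending to $lu$. The map $\psi$ takes at
least $\alpha p$ values on $\Gamma_p\cap B$. Lemma \ref{chord}, applied to
$[y_p,y_p+u_p]$, shows that $lA_p=\psi(lX_p)$ contains a progression of
length $\Omega(p^{1/(d-1)})$, with an implied constant independent of $p$.
This contradicts \eqref{short}, and Theorem \ref{exact} is proved. \qed

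\medskip
Corollary \ref{cor} follows from Theorems \ref{exact}, \ref{lower}(b) and
\ref{upper}(b), with $l_0(d)$ taken to be at least $3$.

\end{document}
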